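\documentclass[reqno,11pt]{amsart}
\usepackage{amsmath,amsthm,amssymb}

\swapnumbers
\theoremstyle{plain}
\newtheorem{theorem}[subsubsection]{Theorem}
\newtheorem*{theorem*}{Theorem}
\newtheorem{proposition}[subsubsection]{Proposition}
\newtheorem{lemma}[subsubsection]{Lemma}
\newtheorem*{lemma*}{Lemma}
\newtheorem{corollary}[subsubsection]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[subsubsection]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[subsubsection]{Remark}
\newtheorem{example}[subsubsection]{Example}

\newcommand{\QQ}{\mathbb Q}
\newcommand{\RR}{\mathbb R}
\newcommand{\CC}{\mathbb C}
\newcommand{\Z}{\mathbb Z}
\newcommand{\A}{\mathbb A}
\newcommand{\Gm}{\mathbb G_m}
\newcommand{\Ff}{\mathcal F}
\newcommand{\UU}{\mathcal U}
\newcommand{\ZZ}{\mathcal Z}
\newcommand{\fa}{\mathfrak a}
\newcommand{\fg}{\mathfrak g}
\newcommand{\fh}{\mathfrak h}
\newcommand{\fm}{\mathfrak m}
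\newcommand{\fu}{\mathfrak u}
\newcommand{\fo}{\mathfrak o}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\ev}{ev}
\DeclareMathOperator{\wt}{wt}
\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\pr}{pr}
\DeclareMathOperator{\covol}{covol}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\RTF}{RTF}

\begin{document}
\numberwithin{equation}{section}
\setcounter{tocdepth}{1}
\title[Theta series and evaluation maps]{Theta series and evaluation maps on smooth affine quotient stacks}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Sakellaridis proved that theta series of linear representations of reductive groups are asymptotically finite. He deduced an ``evaluation map'' at those semisimple points of a smooth affine quotient stack $X/G$ which have connected stabilizer and no critical exponents.

We prove asymptotic finiteness for every smooth affine $G$-variety over a number field, with estimates that can be summed over all semisimple classes. This gives an absolutely convergent geometric expansion with no further hypothesis. At a ``non-resonant'' point, the corresponding term is invariant, and is the only invariant extension of the convergent integral. Non-resonance is strictly weaker than the absence of critical exponents, and allows disconnected stabilizers. In particular, the sum defining Sakellaridis' relative trace formula converges. Some condition is needed for invariance: we prove that no invariant extension exists at the identity of the adjoint quotient of an isotropic semisimple group.
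\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

\subsection{Overview}

Let a reductive group $G$ act on a smooth affine variety $X$ over a number field. Sakellaridis \cite{Sa} proposed to regard the geometric side of a relative trace formula as a sum $\sum_x\ev_x$ of ``evaluation maps'', one for each semisimple rational point of the stack $X/G$. His construction rests on a theorem about linear representations \cite[Theorem 5.7.1]{Sa}. Their theta series are \emph{asymptotically finite}: in each direction to infinity they agree, up to a rapidly decreasing function, with an eigenfunction of a split torus. Luna's slice theorem carries this over to one point $x$ at a time.

That construction has three limitations. The stabilizer of $x$ must be connected. No exponent at $x$ may be ``critical''. Finally, the sum over $x$ in \cite[Definition 6.4.1]{Sa} is not shown to converge, and the slices come with no estimates that are uniform in $x$. In this article I remove the first and third limitations, weaken the second, and show that the second cannot be removed.

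We may assume that the field is $\QQ$, by restriction of scalars, and that $G$ is connected, by changing the presentation of the stack. Fix a positive character $g\mapsto g^\psi$ of $G(\A)$, with $\psi\in\operatorname{Hom}(G,\Gm)\otimes\RR$. In \cite{Sa}, $\psi$ is the character of an eigen-volume form on $X$. The set $X(\QQ)$ is partitioned into \emph{classes} $\fo=\fo_x$, indexed by the $G(\QQ)$-orbits of semisimple points $x$. For $f$ in the space $\Ff(X)$ of Schwartz functions on $X(\A)$, put
$$\Theta_\fo f(g)=g^\psi\sum_{y\in\fo}f(yg),\qquad g\in[G]=G(\QQ)\backslash G(\A).$$
A \emph{regularization} at $x$ is a continuous linear functional on $\Ff(X)$ which equals $\int_{[G]}\Theta_\fo f$ whenever $\Theta_\fo f\in L^1([G])$. It is \emph{invariant} if it is invariant for the action $(gf)(y)=g^\psi f(yg)$ of $G(\A)$.

Let $H$ be the stabilizer of $x$, and $V$ the normal space at $x$ to its orbit. For a cocharacter $\lambda$ of $H$ set
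$$E_x(\lambda)=\psi(\lambda)+\wt(\lambda,V)-\wt(\lambda,\fh),$$
where $\wt$ is the sum of the absolute values of the negative weights. This function is linear on the cones cut out by the roots of $H$ and the weights of $V$. A ray of this fan is \emph{critical} if $E_x$ vanishes on it. Among the critical rays, Definition \ref{defres} singles out the \emph{resonant} ones, by a condition on infinitesimal characters.

\begin{theorem*}
Let $X$ be any smooth affine $G$-variety.
\begin{enumerate}
\item The family $(\Theta_\fo f)_\fo$ is asymptotically finite, as a function on $[G]$ with values in $\ell^1$, and continuously in $f$ \textup{(Theorem \ref{finite})}.
\item There are regularizations $J_\fo$, for all classes $\fo$, such that $\sum_\fo|J_\fo(f)|$ is a continuous seminorm on $\Ff(X)$ \textup{(Theorem \ref{coarse})}.
\item If $x$ is non-resonant, with any stabilizer, then $J_{\fo_x}$ is invariant, and it is the only invariant regularization at $x$. It depends only on the stack, and it equals the evaluation map of \cite{Sa} whenever the latter is defined \textup{(Theorem \ref{evaluation}, \S\ref{ssRTF})}.
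\item If $E_x\le0$, there is exactly one invariant regularization at $x$ if and only if $x$ is non-critical. There is none at the identity of an isotropic semisimple group acting on itself by conjugation \textup{(Theorem \ref{critical}, Example \ref{exadj})}.
\end{enumerate}
\end{theorem*}

The statement one would most like to have is (3) at every point. Part (4) disproves it, and so gives a precise form to an expectation expressed in \cite[\S1.1]{Sa}. One might then guess that an invariant regularization exists exactly when there is no critical exponent. This is also false (Example \ref{exGL3}). For general $\psi$, no criterion in terms of weights can decide existence: in Example \ref{exzeta}, an invariant regularization exists over a number field $k$ if and only if $\zeta_k(\frac12)=0$. I do not determine all the resonant points at which one exists, and I do not discuss spectral expansions.

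The closest earlier results, besides \cite{Sa}, were obtained by truncation. Levy \cite{Levy} treats all linear representations of groups with anisotropic center, without obtaining invariant distributions. Convergent geometric expansions are known for particular nonlinear quotients, such as the adjoint quotient \cite{Arthur,FL} and those of Jacquet--Rallis \cite{Zy1} and Guo--Jacquet \cite{CL}. Zydor \cite{Zy2} regularizes periods of automorphic forms over arbitrary reductive subgroups, using similar fans. Both \cite[\S6.4]{Sa} and \cite{CL} ask how truncation compares with evaluation maps. By (3), an invariant distribution at a non-resonant point is identified as soon as it is known to be a regularization.

I use two ideas from elsewhere. The fan and the argument by Poisson summation come from the linear case \cite{Sa,Levy}. The use of a central element of the enveloping algebra to make a theta integral converge is due to Kudla and Rallis \cite{KR}.

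\subsection{Outline of the paper}

In Section \ref{sec:geometry} the contracting subspace of a representation is replaced by the attractor of a cocharacter, which is a bundle of affine spaces. Poisson summation along its fibers gives asymptotic finiteness in Section \ref{sec:finite}.

In Section \ref{sec:integrals} I define $J_\fo$ on $[G]$, for all classes at once. Its invariance is not a formal consequence of the hypotheses at $x$. The fan for $G$ has more rays than the fan for $H$, and the new rays may be critical. Proposition \ref{stokes} deals with this, by showing that $J_\fo$ is unchanged by certain differential operators along the $G$-orbits. In Section \ref{sec:evaluation}, one such operator is built from the center of the enveloping algebra of $H$, and it makes the integral converge. Section \ref{sec:critical} treats critical points. An elementary lemma is left to Appendix \ref{app}.

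\subsection{General notation}\label{ssnotation}

\begin{itemize}
\item Groups act on the right, and cocharacters are defined over $\QQ$. A cocharacter $\lambda$ determines a parabolic $P_\lambda=M_\lambda U_\lambda$, with positive weights on $U_\lambda$. For $P=MU$, the trace of $\fm$ on $\fu$ is $2\rho_P$.

\item $\Ff(X)$ is the tensor product of $C_c^\infty(X(\A_f))$ with the Schwartz space of $X(\RR)$. The latter is the quotient, by restriction, of the Schwartz space of any affine space in which $X$ is closed \cite{AG}. The symbol $\ll_f$ means that the implied constant is a continuous seminorm of $f$.

\item The complex enveloping algebra $\UU(\fg)$ acts at the real place. Its center is $\ZZ(\fg)$, its augmentation is $\eps$, and its antipode is $u\mapsto u^\vee$. Applying $u$, as a distribution at $1$, to $h\mapsto\phi(gh)$ or $h\mapsto\phi(hg)$ gives $R(u)\phi(g)$ or $L(u)\phi(g)$, respectively. Thus $L(u)\phi(g)=R(\Ad(g_\infty)^{-1}u)\phi(g)$.

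\item $P_0=M_0U_0$ is a minimal parabolic, $\rho=\rho_{P_0}$, and $A\subset M_0$ is the maximal split torus. We put $\fa=\operatorname{Lie}A(\RR)$ and $r=\dim\fa$. The closed \emph{dominant} chamber is $\fa^+$; it contains the central directions. A good maximal compact subgroup gives the Iwasawa map $\log:G(\A)\to\fa$. For a standard parabolic $P$, its projection to $\fa_P$ is $\log_P$, and $\fa_P^+=\fa_P\cap\fa^+$.
\end{itemize}

Let $\mathfrak S_c$ be the set of $g$ with $\alpha(\log g)>-c$ for all simple roots $\alpha$. We need three facts of reduction theory; see \cite[\S2]{Franke} and \cite[\S\S5--6]{Arthur}.
\begin{itemize}
\item[(R1)] There is a compact $\Omega\subset G(\A)$ such that $G(\A)=G(\QQ)e^{\fa^+}\Omega$ and
$$\int_{[G]}|\phi|\ll\int_{\fa^+}\sup_{\kappa\in\Omega}|\phi(e^Y\kappa)|\,e^{-2\rho(Y)}dY.$$
\item[(R2)] For each $c$ there is a $c'$ with the following property. If $\gamma\in G(\QQ)$, both $g$ and $\gamma g$ lie in $\mathfrak S_c$, and $\alpha(\log g)>c'$, then $\gamma$ lies in the maximal parabolic attached to $\alpha$.
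\item[(R3)] For each standard $P$ there are a point $T_P\in\fa_P^+$ and a non-zero, compactly supported positive measure on $U_P(\A)\times\log_P^{-1}(T_P)$, such that
$$\int_{[G]}\phi=\sum_P\int\!\!\int_{\fa_P^+}\phi(ne^Y\kappa)\,e^{-2\rho(Y)}\,dY\,d(n,\kappa).$$
\end{itemize}
The last formula is the partition of \cite[Lemma 6.4]{Arthur}, for one fixed value of the parameter.

\section{Attractors and semisimple classes}\label{sec:geometry}

\subsection{Attractors}

Fix a closed equivariant embedding of $X$ in a representation $W$. We require that the weights of $W$ and the roots span $\fa^*$, as is the case when $W$ is faithful. Their kernels cut $\fa^+$ into a fan $\mathfrak F$ of strictly convex cones. A \emph{ray} is the primitive cocharacter on a one-dimensional cone.

A cocharacter $\lambda$ splits $W$ as $W_-\oplus W_0\oplus W_+$, according to the signs of its weights. Put
$$X^\lambda=X\cap W_0,\qquad X_\lambda=X\cap(W_0\oplus W_-).$$
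The projection $p_\lambda:X_\lambda\to X^\lambda$ sends $v$ to $\lim_{s\to\infty}v\lambda(s)$. Its fibers $X_{\lambda,y}$ are stable under $U_\lambda$. Both schemes are smooth, and their tangent spaces at $y\in X^\lambda$ are $(T_yX)_0$ and $(T_yX)_0\oplus(T_yX)_-$; see \cite{BB} and \cite[\S1.4]{Dr}. Let $\mathcal T\subset X^\lambda\times W_-$ be the vector bundle with fibers $(T_yX)_-$. The next lemma is standard.

\begin{lemma}\label{linear}
There are an isomorphism $X_\lambda\simeq\mathcal T$ and a linear projector $\pr:X^\lambda\times W_-\to\mathcal T$, both over $X^\lambda$ and $M_\lambda$-equivariant.
\end{lemma}

\begin{proof}
As $X^\lambda$ is affine and $M_\lambda$ is reductive, an equivariant surjection of modules onto a vector bundle splits equivariantly. This gives $\pr$. It also splits $I\to I/I^2$, where $I$ is the ideal of $X^\lambda$ in $X_\lambda$. The resulting map $\operatorname{Sym}(I/I^2)\to\QQ[X_\lambda]$ is onto, by induction on the degree for $\lambda$. Thus $X_\lambda$ is closed in $\mathcal T$. Over each component of $X^\lambda$ they have the same dimension, so they are equal.
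\end{proof}

For rational $y$, the fiber $X_{\lambda,y}$ is therefore an affine space. A nowhere vanishing volume form on it is unique up to a scalar. Hence its Tamagawa measure $dv$ is canonical and $U_\lambda(\A)$-invariant. Set
\begin{gather*}
f_{\lambda,y}(g)=g^\psi\int_{X_{\lambda,y}(\A)}f(vg)\,dv,\\
E(\lambda,y)=\psi(\lambda)+\wt(\lambda,T_yX)-\wt(\lambda,\fg).
\end{gather*}
The number $E(\lambda,y)$ depends only on the connected component of $y$ in $X^\lambda$.

Suppose that $\lambda$ lies in the relative interior of $C\in\mathfrak F$. Then $P_\lambda$, $X^\lambda$, $X_\lambda$ and $f_{\lambda,y}$ depend on $\lambda$ only through $C$, and $E(\cdot,y)$ is linear on $C$. A change of variables gives
\begin{equation}\label{eigen}
f_{\lambda,y}(ne^Yg)=e^{E(Y,y)+2\rho(Y)}f_{\lambda,y}(g),\qquad n\in U_\lambda(\A),\ Y\in C.
\end{equation}

\subsection{Classes}\label{ssclasses}

Let $x\in X(\QQ)$ be semisimple, that is, with closed orbit. Let $H$ and $V$ be as in the introduction, and $N\subset V$ the nilpotent cone. Luna's slice theorem (\cite{Luna}, \cite[Theorem 4.1.1]{Sa}) provides an $H$-equivariant embedding $N\hookrightarrow X$ over $\QQ$, with $0\mapsto x$. It identifies $N\times^HG$ with the fiber of $X\to X/\!/G$ through $x$. Define
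\begin{equation}\label{class}
\fo_x=\bigsqcup_{\gamma\in H(\QQ)\backslash G(\QQ)}N(\QQ)\gamma.
\end{equation}
The following lemma shows that this set is independent of the embedding; compare \cite[Proposition 4.1.3]{Sa}.

\begin{lemma}\label{classes}
The sets $\fo_x$ are the equivalence classes of the relation on $X(\QQ)$ generated by $y\sim y\gamma$, for $\gamma\in G(\QQ)$, and $v\sim p_\lambda(v)$, for $v\in X_\lambda(\QQ)$.
\end{lemma}

\begin{proof}
By the rational Hilbert--Mumford theorem \cite[\S4]{Kempf}, every rational point is equivalent to a semisimple one, and every point of $N(\QQ)$ is equivalent to $x$.

It remains to see that $v\in\fo_x$ if and only if $y=p_\lambda(v)\in\fo_x$. These points lie in the same fiber over $X/\!/G$, which we may take to be $N\times^HG$. Let $\pi$ be its projection to $H\backslash G$. Then $\fo_x$ is the set of rational points that $\pi$ maps into $xG(\QQ)$. The point $\pi(v)$ lies in the affine space $(H\backslash G)_{\lambda,\pi(y)}$. The $U_\lambda$-orbit of $\pi(y)$ is open in this space, by comparison of tangent spaces. It is also closed, since $U_\lambda$ is unipotent. Unipotent groups have trivial Galois cohomology, so $\pi(v)\in\pi(y)U_\lambda(\QQ)$.
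\end{proof}

\section{Asymptotically finite theta series}\label{sec:finite}

\subsection{Poisson summation along the attractor}

For a non-zero cocharacter $\lambda\in\fa^+$, put
$$\Theta_\fo^\lambda f=\sum_{y\in\fo\cap X^\lambda}f_{\lambda,y},\qquad d_\lambda(Y)=\min_\mu\frac{\mu(Y)}{\mu(\lambda)}.$$
Here $\mu$ ranges over the weights of $W$ with $\mu(\lambda)\ne0$. If there are none, then $\Theta_\fo^\lambda=\Theta_\fo$ and $d_\lambda=+\infty$.

\begin{theorem}\label{finite}
The sums $\Theta^\lambda_\fo f$ converge absolutely. There is a constant $b$ such that, for every $B\ge0$, for $Y\in\fa^+$, and for $\kappa$ in a fixed compact subset of $G(\A)$,
\begin{align}
\sum_\fo|\Theta_\fo f(e^Y\kappa)|&\ll_f e^{b\|Y\|},\label{moderate}\\
\sum_\fo|\Theta_\fo f(e^Y\kappa)-\Theta^\lambda_\fo f(e^Y\kappa)|&\ll_f e^{b\|Y\|-Bd_\lambda(Y)}\quad\text{if }d_\lambda(Y)\ge0.\label{approx}
\end{align}
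\end{theorem}

\begin{remark}
These estimates are what ``asymptotically finite'' means in this paper. Let $\lambda$ be in the relative interior of $C$. By \eqref{eigen}, $\Theta_\fo^\lambda f$ is a finite sum of eigenfunctions for translation by $e^C$, with at most one exponent for each component of $X^\lambda$. The function $d_\lambda$ is positive on the relative interior of every cone containing $C$, so the difference is rapidly decreasing in those directions. When $X$ is a vector space, one recovers the estimate by which \cite[Theorem 5.7.1]{Sa} is proved in Appendix C there.
\end{remark}

\begin{proof}
The constant $b$ may grow during the proof, but it will not depend on $B$. We may assume that $\psi=0$, that $\kappa=1$, and that $f=f_\infty\otimes f_{\rm fin}$ with $f_{\rm fin}$ fixed. Write $a=e^Y$ and $d=d_\lambda(Y)$. Choose a rational basis $(e_i)$ of weight vectors of $W$, declare it orthonormal, and let $W_\Z$ be its integral span. For a suitable integer $m$, the rational points in the support of $f_{\rm fin}$ lie in $m^{-1}W_\Z$. We have
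\begin{equation}\label{count}
\sum_{y\in m^{-1}W_\Z}(1+|ya|)^{-\dim W-1}\ll e^{b\|Y\|},
\end{equation}
which proves \eqref{moderate}. A point $y$ of $X\cap m^{-1}W_\Z$ outside $X_\lambda$ has a non-zero component in $W_+$, so $|ya|\gg e^d$. The total contribution of these points is therefore bounded as in \eqref{approx}.

By Lemma \ref{classes}, each $X_{\lambda,y}(\QQ)$ lies in the class of $y$. It remains to bound $\sum_{y\in X^\lambda(\QQ)}|\Delta_y|$, where
$$\Delta_y=\sum_{v\in X_{\lambda,y}(\QQ)}f(va)-f_{\lambda,y}(a).$$
Identify $X_\lambda$ with $\mathcal T\subset W_0\oplus W_-$ by Lemma \ref{linear}, and extend $f_\infty|_{\mathcal T}$ to a Schwartz function on $(W_0\oplus W_-)(\RR)$. Enlarge $m$ so that $f_{\rm fin}|_{\mathcal T}$ is supported in $m^{-1}W_\Z\otimes\widehat\Z$ and depends only on the coset modulo $mW_\Z\otimes\widehat\Z$. Only $y\in m^{-1}W_\Z$ contribute. Put $\Lambda_y=\mathcal T_y\cap mW_\Z$, and let $\phi=f_\infty(ya,\cdot)$, a function on the Euclidean space $\mathcal T_{ya}(\RR)$. Then $\Delta_y$ is a combination, with bounded coefficients, of at most $m^{2\dim W}$ expressions
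\begin{equation}\label{bracket}
\sum_{v\in v_0+\Lambda_ya}\phi(v)-\covol(\Lambda_ya)^{-1}\int\phi.
\end{equation}

The projector $\pr_y$ is polynomial in $y$. Hence, for an integer $m'$ independent of $y$, the vectors $m'\pr_y(e_i)$ with $e_i\in W_-$ lie in $\Lambda_y$. They span $\mathcal T_y$. Their translates by $a$ are $m'\pr_{ya}(e_ia)$, and have length at most
$$\eta=c(1+|ya|)^ce^{-d},$$
for a fixed $c$. A non-zero vector $\xi$ of the lattice dual to $\Lambda_ya$ has a non-zero integral pairing with one of these translates. Thus the dual lattice is $\eta^{-1}$-separated, and $\sum_{\xi\ne0}|\xi|^{-B}\ll\eta^B$ for $B>\dim W$.

For all $B,B'$ we have $|\widehat\phi(\xi)|\ll_f|\xi|^{-B}(1+|ya|)^{-B'}$. Moreover $\covol(\Lambda_ya)\ge e^{-b\|Y\|}$, because $\Lambda_y\subset W_\Z$. By Poisson summation, \eqref{bracket} is
$$\ll_f e^{b\|Y\|-Bd}(1+|ya|)^{cB-B'}.$$
Take $B'=cB+\dim W+1$ and sum over $y$ by \eqref{count}. This proves \eqref{approx}. The case $Y=0$, with $\kappa$ arbitrary, also proves the absolute convergence.
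\end{proof}

\section{Regularized integrals on the automorphic quotient}\label{sec:integrals}

\subsection{Central elements}\label{sscenter}

Let $P=MU$ be a standard parabolic. For $z\in\ZZ(\fg)$, let $z_M\in\ZZ(\fm)$ be determined by $z\in z_M+\fu\,\UU(\fg)$. Then
\begin{equation}\label{HC}
R(z)\phi=L(z_M)\phi\qquad\text{if $\phi$ is left $U(\RR)$-invariant.}
\end{equation}
Choose a complex Cartan subalgebra $\mathfrak t$ of $\fm_0$, and a Borel subalgebra between it and $\mathfrak p_0$. Let $\tilde\rho=\tilde\rho_M+\rho_P$ be the half-sum of the positive roots, and $\mathcal W\supset\mathcal W_M$ the absolute Weyl groups. Identify $\ZZ(\fg)$ with the polynomials on $\mathfrak t^*/\mathcal W$ by the Harish-Chandra isomorphism. Do the same for $\ZZ(\fm)$, with a shift by $\rho_P$, so that $z\mapsto z_M$ is the pullback along $\mathfrak t^*/\mathcal W_M\to\mathfrak t^*/\mathcal W$. A one-dimensional representation $\mu$ of $\fm$ then has parameter $\mu+\tilde\rho_M-\rho_P$. An element $\lambda\in\fa_P$ becomes the function $\nu\mapsto\nu(\lambda)+\rho(\lambda)$.

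\begin{lemma}\label{center}
Let $P=P_\lambda$ with $\lambda\in\fa^+$, and let $e\ge0$. Let $\mathcal I\subset\ZZ(\fm)$ be an ideal which contains $\lambda-2\rho(\lambda)-e$ and does not annihilate the character $2\rho_P$. (The second condition is automatic if $e>0$.) Then there is a $z\in\ZZ(\fg)$ with $\eps(z)=1$ and $z_M\in\mathcal I$.
\end{lemma}

\begin{proof}
On the zero set of $\mathcal I$ we have $\nu(\lambda)=\rho(\lambda)+e$. On the other hand $w\tilde\rho(\lambda)\le\rho(\lambda)$, with equality only for $w\in\mathcal W_M$. In that case $w\tilde\rho$ is the parameter of $2\rho_P$, which is excluded. Hence the image of the zero set in $\mathfrak t^*/\mathcal W$ does not contain $\tilde\rho$, the parameter of $\eps$. The image is closed, because the map is finite. Take a polynomial that vanishes on it and equals $1$ at $\tilde\rho$. A sufficiently high power of it has the required properties.
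\end{proof}

\subsection{Cutoff functions}

Call $\omega\in C^\infty(\fa)$ \emph{admissible} if it satisfies two conditions:
\begin{itemize}
\item its support meets $\{Y:\alpha(Y)\ge-1\text{ for all simple }\alpha\}$ in a compact set;
\item there is a $\delta>0$ such that $\partial_{\alpha^\vee}\omega=0$ on $\{\alpha<\delta\}$, for every simple $\alpha$.
\end{itemize}
Derivatives of admissible functions are admissible.

Fix an admissible $\chi$ with $0\le\chi\le1$ and $\chi=1$ near $0$. To construct one, let $\beta$ decrease smoothly from $1$ on $(-\infty,-1]$ to $0$ on $[1,\infty)$. Let $\varpi_\alpha$ be the fundamental weights, and multiply $\prod_\alpha\beta(\varpi_\alpha(Y-T))$ by a bump function of the central component of $Y$. On the support of the $\alpha^\vee$-derivative, $\varpi_\alpha(Y-T)\ge-1$ and all $\varpi_{\alpha'}(Y-T)\le1$. The off-diagonal Cartan integers are non-positive, so $\alpha(Y-T)$ is bounded below there, independently of $T$. Any sufficiently dominant $T$ will therefore do.

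For $\omega$ admissible, $c$ large and $g\in\mathfrak S_c$, put $\omega_t(g)=\omega(t^{-1}\log g)$. The second condition gives
\begin{equation}\label{flat}
\omega_t(g)=\omega(t^{-1}\log_Pg)
\end{equation}
if $\alpha(\log g)<\delta t$ for all simple roots $\alpha$ of $M_P$. Suppose that $g,\gamma g\in\mathfrak S_c$. Choose $P$ so that the simple roots of $M_P$ are those which are at most $c'$ at both points. Then $\gamma\in P(\QQ)$ by (R2), and \eqref{flat} gives $\omega_t(\gamma g)=\omega_t(g)$ for $t>c'/\delta$. So for large $t$, $\omega_t$ is a smooth, compactly supported function on $[G]$. The right derivatives of $\log$ are bounded, hence
\begin{equation}\label{slow}
R(u)\omega_t=\eps(u)\omega_t+O(t^{-1})\quad\text{uniformly on $[G]$, for each }u\in\UU(\fg).
\end{equation}

\subsection{The geometric expansion}

Let $\mathfrak O$ be a set of classes. By \eqref{moderate}, $\Theta f=(\Theta_\fo f)_{\fo\in\mathfrak O}$ is a smooth function with values in $\ell^1(\mathfrak O)$.

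\begin{proposition}\label{expansion}
Let $z\in\ZZ(\fg)$. Assume that $(zf)_{\lambda,y}=0$ for all $f$, whenever $\lambda$ is a ray, $y\in X^\lambda$ belongs to a class in $\mathfrak O$, and $E(\lambda,y)>0$.
\begin{enumerate}
\item We have $\|\Theta(zf)(e^Y\kappa)\|\ll_fe^{2\rho(Y)}$, for $Y\in\fa^+$ and $\kappa$ in a compact set.
\item As $t\to\infty$, $\int_{[G]}\Theta(zf)\chi_t$ is a polynomial in $t$ plus $O(t^{-1})$. The coefficients lie in $\ell^1(\mathfrak O)$ and have norm $\ll_f1$.
\item If the same vanishing also holds when $E(\lambda,y)=0$, then $\int_{[G]}\|\Theta(zf)\|\ll_f1$.
\end{enumerate}
\end{proposition}

\begin{proof}
Subdivide $\mathfrak F$ into simplicial cones without adding rays. Let $\sigma$ be one of these cones, of full dimension in some $\fa_P^+$, with rays $\lambda_1,\dots,\lambda_l$. For $(n,\kappa)$ in a compact subset of $U_P(\A)\times G(\A)$, put
$$\Psi(s)=e^{-2\rho(Y)}\Theta(zf)(ne^Y\kappa),\qquad Y=\sum s_i\lambda_i,\quad s\in\RR_{\ge0}^l.$$
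Consider the finitely many numbers $E(\lambda_i,y)$, with $y$ in a class of $\mathfrak O$, for which $f\mapsto(zf)_{\lambda_i,y}$ is non-zero. Let $p_i$ be the monic polynomial with simple roots whose set of roots consists of these numbers and $-1$. All its roots are $\le0$.

Since $n\in P_{\lambda_i}(\A)$, it commutes with $e^{s_i\lambda_i}$ modulo $U_{\lambda_i}(\A)$. By \eqref{eigen}, $p_i(\partial_i)$ annihilates the function obtained from $\Psi$ on replacing $\Theta$ by $\Theta^{\lambda_i}$. The element $e^{-Y}ne^Y\kappa$ stays in a compact set. No weight changes sign on $\sigma$, so $d_{\lambda_i}(Y)\ge s_i$. Finally, derivatives in $s$ amount to derivatives of the test function $\kappa zf$. Thus \eqref{approx} shows that $p_i(\partial_i)\Psi$ and each of its derivatives are $\ll_fe^{-s_i}$ on the region where $s_i$ is the largest coordinate.

The lemma of Appendix \ref{app} now applies. It gives, for some $c>0$,
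\begin{equation}\label{decay}
\|\Psi(s)\|\ll_f\exp\Big(-c\sum_{p_i(0)\ne0}s_i\Big).
\end{equation}
This proves (1) and (3). By (R3) and \eqref{flat}, for $\omega$ admissible and $t$ large,
\begin{equation}\label{sectors}
\int_{[G]}\Theta(zf)\,\omega_t=\sum_{P,\sigma}c_\sigma\int\!\!\int_{\RR_{\ge0}^l}\Psi(s)\,\omega\Big(\frac{Y+T_P}t\Big)\,ds\,d(n,\kappa),
\end{equation}
with constants $c_\sigma>0$. The second part of the same lemma gives (2).
\end{proof}

Only finitely many pairs $(\lambda,E(\lambda,y))$ occur with $\lambda$ a ray. For each pair with $e=E(\lambda,y)>0$, apply Lemma \ref{center} to the ideal generated by $\lambda-2\rho(\lambda)-e$. Let $z_0$ be the product of the resulting elements. Then $\eps(z_0)=1$. By \eqref{eigen} and \eqref{HC}, $z_0$ satisfies the hypothesis of the proposition for the set of all classes.

\begin{definition}
$J_\fo(f)$ is the constant term of the polynomial in $t$ which approximates $\int_{[G]}\Theta_\fo(z_0f)\chi_t$.
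\end{definition}

\begin{theorem}\label{coarse}
Each $J_\fo$ is a regularization, and $\sum_\fo|J_\fo(f)|\ll_f1$.
\end{theorem}

\begin{proof}
The estimate is Proposition \ref{expansion}(2). We have $\int\Theta_\fo(z_0f)\chi_t=\int\Theta_\fo f\cdot R(z_0^\vee)\chi_t$. By \eqref{slow}, $R(z_0^\vee)\chi_t$ is bounded and tends pointwise to $1$. So if $\Theta_\fo f$ is integrable, this expression tends to $\int\Theta_\fo f$.
\end{proof}

\subsection{Differential operators along the orbits}

A \emph{covariant} is an element $\mathbf u=\sum_ja_j\otimes u_j$ of $\CC[X]\otimes\UU(\fg)$ such that $\mathbf u(yg)=\Ad(g)^{-1}\mathbf u(y)$. Covariants are multiplied pointwise. Evaluating the $a_j$ at the real place, put
$$D_{\mathbf u}f=\sum_ju_j^\vee(a_jf).$$
This operator commutes with $G(\A)$. If $\eps\circ\mathbf u=0$, its image lies in $\fg\cdot\Ff(X)$, and is annihilated by every continuous invariant functional. The next proposition shows that $J_\fo$ has a weak form of this property, for every class.

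\begin{proposition}\label{stokes}
If $\mathbf v$ is a covariant with $\eps\circ\mathbf v=0$, then $J_\fo(D_{\mathbf v^{r+1}}f)=0$.
\end{proposition}

\begin{proof}
Since $z_0$ is central, integration by parts gives
\begin{gather*}
\int_{[G]}\Theta_\fo(z_0D_{\mathbf v^{r+1}}f)\,\chi_t=\int_{[G]}\Theta_\fo(z_0(a_gf))(g)\,dg,\\
\text{where}\quad a_g(y)=R(\mathbf v(y)^{r+1})\chi_t(g).
\end{gather*}
By \eqref{slow}, $a_g$ stays bounded in a fixed finite-dimensional subspace of $\CC[X]$. Write $g=e^Y\kappa$ as in (R1). Then $a_g=0$ unless $Y/t$ lies in a fixed compact set. We will show that the integrand is $O(t^{-r-1}e^{2\rho(Y)})$. By (R1) the integral is then $O(t^{-1})$, which proves the proposition.

By compactness, we may assume that $Y/t$ is close to a given $Y_0\in\fa^+$. If $Y_0=0$ then $a_g=0$. Otherwise, let $C$ be the cone of $\mathfrak F$ that contains $Y_0$ in its relative interior. Choose $\lambda$ in that relative interior, and put $P=P_\lambda=MU$. Then $d_\lambda(Y)\gg t$, and \eqref{flat} holds near $g$.

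Let $\UU_{\ge0}\subset\UU(\fg)$ be the subalgebra on which $\lambda$ has non-negative weights. By the Poincar\'e--Birkhoff--Witt theorem, it is the direct sum of $\UU(\fm)$ and the ideal $\UU_{\ge0}\cap\fu\,\UU(\fg)$. We obtain an $A$-invariant homomorphism
$$q:\UU_{\ge0}\to\UU(\fm)\to\operatorname{Sym}(\fa_{P,\CC}),$$
which preserves $\eps$. On functions of $\log_P$, the operator $L(u)$ acts as the constant coefficient operator $q(u)$.

Let $y\in X_\lambda(\CC)$. Then $\Ad(\lambda(s))^{-1}\mathbf v(y)$ converges as $s\to\infty$, so $\mathbf v(y)\in\UU_{\ge0}$. The polynomial $q(\mathbf v(y))$ has no constant term. Therefore
$$a_g(yg_\infty)=L(\mathbf v(y)^{r+1})\chi_t(g)=\sum_{|I|\ge r+1}b_I(y)\,t^{-|I|}\,(\partial^I\chi)(t^{-1}\log_Pg).$$
Here the $b_I$ are finitely many $A$-invariant regular functions on $X_\lambda$, independent of $g$ and $t$. By their invariance, we may replace $yg_\infty$ on the left by $y\kappa_\infty$. Extend the $b_I$ to $X$, and let $a'(y)$ be the sum on the right with $b_I(y\kappa_\infty^{-1})$ in place of $b_I(y)$. Then $a_g=a'+a''$ in a fixed finite-dimensional space, where $a'=O(t^{-r-1})$, while $a''$ is bounded and vanishes on $X_\lambda g_\infty$.

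The contribution of $a'$ has the required size, by Proposition \ref{expansion}(1). Each function $(a''f)_{\lambda,y}$ vanishes on $M(\RR)g$. By \eqref{HC}, $\Theta^\lambda_\fo(z_0(a''f))(g)=0$. Hence $\Theta_\fo(z_0(a''f))(g)=O(e^{-t})$, by \eqref{approx}.
\end{proof}

\section{Evaluation maps}\label{sec:evaluation}

Fix a semisimple point $x$, with $H$, $V$, $N$ and $\fo=\fo_x$ as in \S\ref{ssclasses}.

\subsection{Resonance}

Call $x$ \emph{degenerate} if a non-trivial central split torus of the identity component $H^0$ acts trivially on $V$. As in \cite[\S6.2]{Sa}, such points count as critical. We also count them as resonant.

If $x$ is not degenerate, the previous sections apply to the action of $H^0$ on $V$, with $W=V$ and the restriction of $\psi$. The class of $0$ is $N(\QQ)$, and we denote its theta series by
$$\theta\Phi(h)=h^\psi\sum_{v\in N(\QQ)}\Phi(vh),\qquad\Phi\in\Ff(V).$$
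All the numbers $E(\lambda,y)$ for this action are equal to $E_x(\lambda)$. Since $T_xX\simeq V\oplus\fg/\fh$, this is also the number $E(\lambda,x)$ for $G$ acting on $X$. For a ray $\lambda$ of $(H^0,V)$, with parabolic $P=MU\subset H^0$, consider the character
$$\psi_\lambda=\psi-\tr(\,\cdot\,|V_-)-2\rho_P$$
of $\fm$. It satisfies $\psi_\lambda(\lambda)=E_x(\lambda)$.

\begin{definition}\label{defres}
The ray $\lambda$ is \emph{critical} if $E_x(\lambda)=0$. It is \emph{resonant} if $\eps(z)=0$ for every $z\in\ZZ(\fm)$ which annihilates $\CC[V^\lambda]\otimes\psi_\lambda$. A non-degenerate point is critical, or resonant, if one of its rays is.
\end{definition}

Thus resonance means that the infinitesimal character of the trivial representation lies in the Zariski closure of those occurring in $\CC[V^\lambda]\otimes\psi_\lambda$. A non-critical ray is non-resonant, as one sees by taking $z=1-\lambda/E_x(\lambda)$.

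\begin{lemma}\label{regelement}
If $x$ is non-resonant, there is an $H$-invariant $u\in\ZZ(\fh)$ with $\eps(u)=1$ and
\begin{equation}\label{integrable}
\int_{[H^0]}|\theta(u\Phi)|\ll_\Phi1.
\end{equation}
\end{lemma}

\begin{proof}
Let $\lambda$ be a ray with $e=E_x(\lambda)\ge0$. Let $\mathcal I\subset\ZZ(\fm)$ be the annihilator of $\CC[V^\lambda]\otimes(\psi_\lambda+2\rho_P)$. It contains $\lambda-2\rho(\lambda)-e$. By non-resonance, it does not annihilate the character $2\rho_P$. For $m\in M(\RR)$ we have
$$\Phi_{\lambda,y}(mh)=m^\psi|\det(m|V_-)|^{-1}\,\Phi^h(ym),$$
where $\Phi^h(y)=h^\psi\int_{V_-(\A)}\Phi((y+v)h)\,dv$. Thus an element of $\mathcal I$ acts on $\Phi_{\lambda,y}$, from the left, through a differential operator on $V^\lambda(\RR)$. This operator annihilates all polynomials, so it is zero.

By Lemma \ref{center} and \eqref{HC}, there is a $u_\lambda\in\ZZ(\fh)$ with $\eps(u_\lambda)=1$ and $(u_\lambda\Phi)_{\lambda,y}=0$ for all $\Phi$ and $y$. Let $u$ be the product of all the $u_\lambda$ and their conjugates under $H(\CC)/H^0(\CC)$. Proposition \ref{expansion}(3) gives \eqref{integrable}.
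\end{proof}

\subsection{Descent to the slice}

Every $H$-invariant $u\in\ZZ(\fh)$ has an \emph{extension}, by which I mean a covariant $\mathbf u$ on $X$ with $\mathbf u|_N=u^\vee$ and $\eps\circ\mathbf u=\eps(u)$. Indeed, $(v,g)\mapsto\Ad(g)^{-1}(u^\vee-\eps(u))$ is an equivariant map from the closed subvariety $N\times^HG$ to a finite-dimensional submodule of $\ker\eps$. It extends equivariantly to $X$ by complete reducibility, and we add back the constant $\eps(u)$.

\begin{lemma}\label{descent}
\begin{enumerate}
\item For each $f\in\Ff(X)$ there is an $F\in\Ff(V\times G)$ with
\begin{equation}\label{lift}
g^\psi f(vg)=\int_{H^0(\A)}h^\psi F(vh,h^{-1}g)\,dh,\qquad v\in N(\A),\ g\in G(\A).
\end{equation}
If $H$ is connected, every $F$ arises in this way.
\item Let $u\in\ZZ(\fh)$ be $H$-invariant and satisfy \eqref{integrable}, and let $\mathbf u$ be an extension. Put $\bar F(v)=\int_{G(\A)}F(v,g)\,dg$. Then $\Theta_\fo(D_{\mathbf u}f)$ is integrable, and
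$$\int_{[G]}\Theta_\fo(D_{\mathbf u}f)=\frac1{[H(\QQ):H^0(\QQ)]}\int_{[H^0]}\theta(u\bar F).$$
\end{enumerate}
\end{lemma}

\begin{proof}
(1) Multiplying $F$ by $g^\psi$ reduces us to the case $\psi=0$. The variety $X'=V\times^{H^0}G$ is smooth and affine. Its closed subvariety $N'=N\times^{H^0}G$ has a finite map $\pi$ to $X$.

The function $f\circ\pi$ extends to an element of $\Ff(X')$. On the finite adeles this holds because $\pi$ is proper. At the real place, embed $X'$ in an affine space, and extend $\pi$ to a polynomial map from that space to $W$. Finiteness gives $|y|^2\le c(1+|\pi(y)|^2)^c$ on $N'(\RR)$, for some $c$. Multiply $f_\infty\circ\pi$ by a bump function, equal to $1$ on $[0,1]$, of the ratio of the two sides. The product is a Schwartz function.

Now $V\times G\to X'$ is a torsor under the connected group $H^0$. It is open on adelic points, by Lang's theorem and Hensel's lemma. Its image is the preimage of a $G(\A)$-orbit in $(H^0\backslash G)(\A)$. All these orbits are open, hence closed. Integration along the fibers therefore maps $\Ff(V\times G)$ onto the restrictions of $\Ff(X')$ to the image. At the real place this uses the surjectivity of the push-forward of Schwartz measures under a surjective Nash submersion \cite[Proposition 3.1.2]{Sa}. This gives $F$. If $H$ is connected, $\pi$ is a closed embedding, and the steps can be reversed.

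(2) Fix $v\in N(\QQ)$, and consider the functions $g\mapsto g^\psi f(vg)$. On them, $D_{\mathbf u}$ acts as the transpose of the operator
$$\phi\mapsto R(\mathbf u(vg_\infty))\phi(g)=L(u^\vee)\phi(g),$$
that is, as $L(u)$. Write $F_g=F(\cdot,g)$. From \eqref{class}, \eqref{lift} and the $H$-invariance of $u$, we get
$$\Theta_\fo(D_{\mathbf u}f)(g)=\sum_{\gamma\in H(\QQ)\backslash G(\QQ)}\int_{H^0(\A)}\theta(uF_{h^{-1}\gamma g})(h)\,dh.$$
Its integral over $[G]$ unfolds to
$$\frac1{[H(\QQ):H^0(\QQ)]}\int_{G(\A)}\int_{[H^0]}\theta(uF_g)(h)\,dh\,dg.$$
The double integral converges absolutely by \eqref{integrable}, which justifies the unfolding.
\end{proof}

\subsection{Invariance and uniqueness}

\begin{theorem}\label{evaluation}
Let $x$ be non-resonant. Then $\ev_x:=J_\fo$ is invariant, and it is the only invariant regularization at $x$. With $u$ as in Lemma \ref{regelement} and $F$ as in \eqref{lift},
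\begin{equation}\label{formula}
\ev_x(f)=\frac1{[H(\QQ):H^0(\QQ)]}\int_{[H^0]}\theta(u\bar F).
\end{equation}
In particular, $\ev_x$ is independent of $z_0$, $\chi$, the maximal compact subgroup and the slice.
\end{theorem}

\begin{proof}
Let $\mathbf u$ be an extension of $u$. Put $\mathbf v=1-\mathbf u$ and $D=1-D_{\mathbf v^{r+1}}$. The covariant $1-\mathbf v^{r+1}$ extends $1-(1-u)^{r+1}$, which is a multiple of $u$ and so satisfies \eqref{integrable}. By Lemma \ref{descent}, $\Theta_\fo(Df)$ is integrable for all $f$. Proposition \ref{stokes} and Theorem \ref{coarse} give
$$J_\fo(f)=J_\fo(Df)=\int_{[G]}\Theta_\fo(Df).$$
The last expression is invariant, because $D$ commutes with $G(\A)$.

Conversely, let $I$ be any invariant regularization. Since $f-D_{\mathbf u}f\in\fg\cdot\Ff(X)$, we have $I(f)=I(D_{\mathbf u}f)$. By Lemma \ref{descent}, this is the right-hand side of \eqref{formula}.
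\end{proof}

\subsection{The relative trace formula}\label{ssRTF}

Let $\mathcal X$ be the quotient stack of a smooth affine variety by any reductive group. Present it as a quotient by $\GL_n$, and then replace the variety by the complement of the zero section in its canonical bundle. We get $\mathcal X=X/G$ with $G=\GL_n\times\Gm$. The differential of the tautological form is a nowhere vanishing eigen-volume form $\omega_X$ on $X$. So the existence of such a form, which is assumed in \cite[\S6.4]{Sa}, is no restriction.

Let $\psi$ be the character of $\omega_X$. Through $f\mapsto f|\omega_X|$ and the choice of Haar measure, the global Schwartz space $\mathcal S(\mathcal X(\A))$ of \cite[\S\S3.4, 4.3]{Sa} is the space of coinvariants of $\Ff(X)$. Since $G$ has trivial Galois cohomology, the semisimple rational points of $\mathcal X$ correspond to our classes.

The functional $\ev_x$ does not depend on the presentation. Let $p:X'\to X$ be a $G$-equivariant torsor under a connected reductive group $G'$, and let $x'$ be a rational point over $x$. The stabilizers and slices at $x'$ and $x$ agree, and $\fo_{x'}/G'(\QQ)=\fo_x$ by \eqref{class}. Hence $\int_{[G']}\Theta_{\fo_{x'}}f'=\Theta_{\fo_x}(p_!f')$, where $p_!$ is integration along the fibers. By Fubini's theorem, $\ev_x\circ p_!$ is an invariant regularization at $x'$, so it equals $\ev_{x'}$. Any two presentations in which $x$ lifts are related in this way to their fiber product over $\mathcal X$. A change of eigen-volume form does not alter the theta series of a given measure, by the product formula.

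Now let $H$ be connected and $x$ non-critical. The identification of stalks in \cite[\S\S4.2--4.3]{Sa} lifts a measure to the product of the slice with $G$, and pushes it forward to the slice. On the nilpotent cone, it sends $f$ to the class of $\bar F$. The evaluation map of \cite[\S6.2]{Sa} is thus the regularized integral $\int^*_{[H]}\theta\bar F$ defined there. That integral is continuous and invariant \cite[Proposition 5.6.1]{Sa}, so we may replace $\bar F$ by $u\bar F$. Then only convergent exponents remain, and we get \eqref{formula}. The two definitions therefore agree.

Theorems \ref{coarse} and \ref{evaluation} now give:

\begin{corollary}
The sum of $\ev_x$ over the non-resonant semisimple points of $\mathcal X$ converges absolutely, and defines a continuous functional on $\mathcal S(\mathcal X(\A))$. In particular, this holds for the sum $\RTF_{\mathcal X}$ of \cite[Definition 6.4.1]{Sa}, under the hypotheses made there.
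\end{corollary}

\section{Critical exponents}\label{sec:critical}

\subsection{An obstruction}

\begin{theorem}\label{critical}
Assume that $E_x\le0$.
\begin{enumerate}
\item There is exactly one invariant regularization at $x$ if and only if $x$ is non-critical.
\item Suppose that $H$ is connected, that $x$ is not degenerate, and that the critical rays are exactly the rays of a non-zero simplicial cone $C$ of the fan of $(H,V)$. Then there is no invariant regularization at $x$.
\end{enumerate}
\end{theorem}

\begin{proof}
(1) The non-critical case is Theorem \ref{evaluation}. Let $x$ be critical. It suffices to find a non-zero continuous invariant functional which vanishes on $f$ whenever $\Theta_\fo f$ is integrable.

First, $E(\lambda,y)\le0$ for every $\lambda$ and every $y\in\fo\cap X^\lambda$. Indeed, after a rational conjugation $y\in N(\QQ)$. Then $\lambda$ fixes the image $x$ of $y$ in $H\backslash G$, so it fixes the line through $y$ in $N$. Hence $E(\lambda,y)=E_x(\lambda)$. Proposition \ref{expansion} therefore applies with $z=1$ and $\mathfrak O=\{\fo\}$. Let $d$ be the largest degree of the polynomials that it produces, as $f$ varies.

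I claim that $d>0$. There is a $\lambda\ne0$ with $E_x(\lambda)=0$. In the degenerate case, this is because $E_x(\pm\lambda)=\pm\psi(\lambda)$ for a central $\lambda$ acting trivially. Conjugating, we may assume that $\lambda\in\fa^+$. Take $f\ge0$, positive on $x\Omega'$ for a large compact set $\Omega'\subset G(\A)$. Consider the term $P=P_\lambda$ of (R3). Since $\Theta^\lambda_\fo f\ge f_{\lambda,x}$, formulas \eqref{eigen} and \eqref{approx} bound its integrand below by a positive constant, for all large $Y$ in a tube around $\RR_{\ge0}\lambda$. Thus $\int\Theta_\fo f\cdot\chi_t\to\infty$, which proves the claim.

The coefficient of $t^d$ is a non-zero continuous functional, and it vanishes when $\Theta_\fo f$ is integrable. For fixed $g_0$ there is a $c$ with $|\chi_t(gg_0)-\chi_t(g)|\ll t^{-1}\chi_{ct}(g)$. Also $|f|$ is dominated by a Schwartz function. So translating $f$ changes $\int\Theta_\fo f\cdot\chi_t$ by $O(t^{d-1})$, and the coefficient is invariant.

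(2) We work with $H$ and $V$ in place of $G$ and $X$. Let $\lambda_1,\dots,\lambda_d$ be the rays of $C$, and fix $\Phi\ge0$ with $\Phi(0)>0$. I claim that there is a $c(\Phi)>0$ such that, for all admissible $\omega$,
\begin{equation}\label{leading}
\lim_{t\to\infty}t^{-d}\int_{[H]}\theta\Phi\cdot\omega_t=c(\Phi)\int_{\RR_{\ge0}^d}\omega\Big(\sum s_i\lambda_i\Big)\,ds.
\end{equation}
Use \eqref{sectors} with $z=1$. By \eqref{decay}, $\Psi$ is bounded and decays exponentially in the coordinates of the non-critical rays. A cone $\sigma$ which does not have $C$ as a face contributes $O(t^{d-1})$. For the other cones, rescale the $d$ critical coordinates by $t$. Let $\lambda$ be in the relative interior of $C$. By \eqref{approx}, $\Psi$ then converges almost everywhere to $e^{-2\rho(Y)}\theta^\lambda\Phi(ne^Y\kappa)$. This limit is independent of the critical coordinates by \eqref{eigen}. It is positive, since $\theta^\lambda\Phi\ge\Phi_{\lambda,0}>0$. Dominated convergence gives \eqref{leading}.

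In the notation of \S\ref{sscenter}, let $u\in\ZZ(\fh)$ correspond to the polynomial
$$\hat u(\nu)=\prod_{i=1}^d\ \prod_{\lambda'\in\mathcal W\lambda_i}\big(\nu(\lambda')-\rho(\lambda_i)\big).$$
Then $\eps(u)=0$. For $M=M_{\lambda_i}$, the element $u_M$ is divisible by $\lambda_i-2\rho(\lambda_i)$. By \eqref{eigen}, \eqref{HC} and Proposition \ref{expansion}(3), $u$ satisfies \eqref{integrable}.

On functions of $\log$, $R(u^\vee)$ acts by a constant coefficient operator. Its eigenvalue on $e^\mu$, for $\mu\in\fa^*$, is $\hat u(\tilde\rho-\mu)$. The factor with $\lambda'=\lambda_i$ equals $-\mu(\lambda_i)$, and the other factors are non-zero at $\mu=0$. Hence
$$R(u^\vee)\chi_t=c\,t^{-d}(\partial_{\lambda_1}\cdots\partial_{\lambda_d}\chi)_t+\sum_{j>d}t^{-j}\omega^{(j)}_t,$$
with $c\ne0$ and finitely many admissible $\omega^{(j)}$. By \eqref{leading},
$$\int_{[H]}\theta(u\Phi)=\lim_{t\to\infty}\int_{[H]}\theta\Phi\cdot R(u^\vee)\chi_t=(-1)^dc\,c(\Phi)\ne0.$$

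Choose $F$ with $\bar F=\Phi$, a corresponding $f$ as in Lemma \ref{descent}, and an extension $\mathbf u$ of $u$. By that lemma, every regularization is non-zero on $D_{\mathbf u}f$. But $D_{\mathbf u}f\in\fg\cdot\Ff(X)$, so no regularization is invariant.
\end{proof}

\subsection{Examples}

\begin{example}\label{exadj}
Let an isotropic connected semisimple group $G$ act on itself by conjugation, and let $x=1$. Then $H=G$, $V=\fg$ and $E_x=0$. Theorem \ref{critical}(2) applies with $C=\fa^+$. So the unipotent part of the Arthur--Selberg kernel has no invariant regularization. This is consistent with the invariant trace formula \cite{Arthur2}, whose terms need not equal the integral of the kernel when that integral converges.

Similarly, suppose that $H$ is connected and semisimple of split rank one, and that $V$ is arbitrary. There is a single ray, and an invariant regularization exists if and only if it is non-critical.
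\end{example}

\begin{example}\label{exGL3}
Here is a critical point which is non-resonant. Let $G=\GL_3$ act on $X=\mathrm{std}\oplus\det^2\oplus\det^{-2}$. Take $\psi=\det$, the character of the volume form. At $x=0$, for dominant $\lambda=(l_1,l_2,l_3)$,
$$E_x(\lambda)=\sum_i\max(l_i,0)+2|l_1+l_2+l_3|-2(l_1-l_3).$$
The rays and their values are:
$$\begin{array}{cr|cr|cr}
(1,1,1)&9&(2,-1,-1)&-4&(0,0,-1)&0\\
(1,1,0)&4&(1,0,-1)&-3&(0,-1,-1)&2\\
(1,0,0)&1&(1,1,-2)&-4&(-1,-1,-1)&6
\end{array}$$
For the critical ray $\lambda=(0,0,-1)$ we have $M=\GL_2\times\GL_1$ and $\psi_\lambda=(-2,-2,0)$, and $V^\lambda$ is the standard representation of $\GL_2$. The infinitesimal characters of $\GL_2$ on $\CC[V^\lambda]\otimes\psi_\lambda$ are $(j-\frac32,-\frac52)$, for $j\ge0$. The symmetric polynomial $(\nu_1+\frac52)(\nu_2+\frac52)$ vanishes on all of them, but not at $(\frac12,-\frac12)$. So $0$ is non-resonant.

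The other semisimple points are $(0,b,c)$ with $bc\ne0$. Their stabilizer is the disconnected group $\{\det^2=1\}$, and $E_x$ is negative on their rays, which are those of the middle column. Thus $\sum_x\ev_x$ is defined and invariant for this stack, although no semisimple point satisfies the hypotheses of \cite{Sa}.

The functional $\ev_0$ is non-zero. The nilpotent cone is $\{bc=0\}$. Take $f=f_1(v)f_2(b,c)$, with $f_1\ge0$ non-zero, $f_1(0)=0$ and $f_2(0,\cdot)=0$. Let $f_2(\cdot,0)=\phi\otimes1_{\widehat\Z}$, where $\phi\in C_c^\infty(\RR_{>0})$ has $\int\phi(b)\,db=0$ and $\int\phi(b)\,db/b\ne0$. By Siegel's mean value theorem for $\SL_3$, the integral of the theta series converges absolutely. It is a non-zero multiple of
$$\int_0^\infty\sum_{j\ge1}\phi(jb)\,\frac{db}b=\zeta(0)\int_0^\infty\phi(b)\,\frac{db}b\ne0.$$
\end{example}

\begin{example}\label{exzeta}
Let $\Gm^2$ act on the plane over a number field $k$, with $(a,b)^\psi=|b|^{1/2}$. There is a single class. I claim that it has an invariant regularization if and only if $\zeta_k(\frac12)=0$.

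Suppose that $\Theta f$ is integrable, and put $f_a(y)=\sum_{\xi\in k}f(\xi a,y)$. For almost every $a$, integrability in $b$ forces $f_a(0)=\widehat{f_a}(0)=0$. The integral over $b$ is then Tate's zeta integral $Z(f_a,\frac12)$, which is a multiple of $\zeta_k(\frac12)$. If this number vanishes, the zero functional is an invariant regularization.

Otherwise, choose $f_2$ with $f_2(0)=\widehat{f_2}(0)=0$ and $Z(f_2,\frac12)\ne0$. Choose $f_1$ with $\widehat{f_1}(0)=0$ and $f_1(0)\ne0$, and an idele $a_0$ with $|a_0|\ne1$. Every invariant functional annihilates $(a_0f_1-f_1)\otimes f_2$. Yet the theta series of this function is integrable, and its integral is a non-zero multiple of $f_1(0)Z(f_2,\frac12)\log|a_0|$.

Both cases occur: $\zeta_\QQ(\frac12)\ne0$, while Armitage \cite{Armitage} found a field with $\zeta_k(\frac12)=0$.
\end{example}

\appendix

\section{Asymptotically finite functions on an orthant}\label{app}

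\begin{lemma*}
Let $\Psi$ be a smooth function on $O=\RR_{\ge0}^l$ with values in a Banach space. Let $p_1,\dots,p_l$ be non-constant monic polynomials with simple real roots $\le0$. Assume that $p_i(\partial_i)\Psi$ and each of its derivatives are bounded by a constant times $e^{-s_i}$, on the region where $s_i=\max_js_j$. Then:
\begin{enumerate}
\item There is a $c>0$, depending only on the $p_i$, such that $\|\Psi(s)\|\ll\exp(-c\sum_{p_i(0)\ne0}s_i)$.
\item For $\omega\in C_c^\infty(\RR^l)$ and $s^0\in\RR^l$, the integral $\int_O\Psi(s)\,\omega((s+s^0)/t)\,ds$ is a polynomial in $t$, up to an error $\ll t^{-1}$.
\end{enumerate}
The implied constants and the coefficients of the polynomial are bounded linearly in terms of finitely many of the constants in the hypothesis, and finitely many derivatives of $\Psi$ at $0$.
\end{lemma*}

\begin{proof}
In one variable, variation of constants gives
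$$\phi(s)=\sum_{j<\deg p}\phi^{(j)}(0)k_j(s)+\int_0^sk(s-s')\,(p(\partial)\phi)(s')\,ds',$$
where $k$ and the $k_j$ are combinations of the functions $e^{as}$ with $p(a)=0$. Apply this in each variable. It expresses $\Psi$ as a finite linear combination of convolutions
$$\big(e^{\sum a_is_i}1_O\big)*m,\qquad p_i(a_i)=0.$$
Here $m$ is a measure on a face $\{s_i=0\text{ for }i\notin I\}$, whose density is a derivative of $\prod_{i\in I}p_i(\partial_i)\Psi$. It is a point mass if $I$ is empty. Otherwise, at each point of the face the largest coordinate has its index in $I$. By the hypothesis, $\int e^{c\sum s_i}d\|m\|<\infty$ for small $c>0$. This gives (1).

On $\RR$ we have $e^{as}1_{s\ge0}=1_{s\ge0}*(\delta_0+ae^{as}1_{s\ge0}\,ds)$. Therefore $\Psi=1_O*m'$, where $m'$ is a measure on $O$ with a finite exponential moment. Put $\tilde\omega(s)=\int_{s+O}\omega$. The integral in (2) equals
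$$t^l\int\tilde\omega\big((s+s^0)/t\big)\,dm'(s).$$
All derivatives of $\tilde\omega$ are bounded. Its Taylor expansion at $0$, to order $l$, gives (2).
\end{proof}

\end{document}
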